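\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Moving arcs and equimultiplicity]{Arcs with a moving base point\\ and equimultiplicity of $\mu$-constant families}
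\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Fern\'andez de Bobadilla and Pe{\l}ka that $\mu$-constant families of isolated hypersurface singularities are equimultiple. Two members of the family are compared by solving a single Cauchy--Riemann equation in one variable with Schauder's fixed point theorem. The proof uses no Floer homology, symplectic geometry, resolution of singularities or Milnor fibration.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Put $R=\C[\![z_1,\dots,z_n]\!]$ and let $\fm\subseteq R$ be the maximal ideal. A hypersurface germ at the origin is given by a series $f\in\fm$. Its \emph{multiplicity} $\nu(f)$ is the lowest degree of a monomial occurring in $f$. Its \emph{Milnor number} is $\mu(f)=\dim_\C R/J(f)$, where the ideal $J(f)$ is generated by the partial derivatives of $f$. We call a family $(f_t)_{t\in[0,1]}$ of such series \emph{continuous} if every coefficient of $f_t$ depends continuously on $t$.

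Our purpose is to give an elementary proof of the following result.

\begin{theo}[{Fern\'andez de Bobadilla--Pe{\l}ka \cite[Theorem 1.1]{FP}}]\label{theo:main}
Let $f_t\in\fm$, $t\in[0,1]$, be a continuous family whose members all have the same finite Milnor number. Then they all have the same multiplicity.
\end{theo}

The condition $f_t\in\fm$ is implicit in \cite{FP}; it is needed to exclude families such as $t+z^2$.

\subsection{Summary of the approach}\label{sec:summary}

By a standard reduction, it is enough to take a holomorphic $\mu$-constant family $f(z,t)=f_t(z)$ and to show that $\nu(f_0)\leq\nu(f_\tau)$ for small $\tau$. For such a family, a classical inequality of L\^e--Saito and Teissier provides a \emph{continuous} map $v$ with values in $\C^n$ such that
\begin{equation}\label{eq:v}
\frac{\partial f}{\partial t}+\sum_{i=1}^n v_i\frac{\partial f}{\partial z_i}=0.
\end{equation}
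If $v$ were holomorphic, the flow of $\frac{\partial}{\partial t}+v$ would carry holomorphic arcs to holomorphic arcs, and would preserve the order of $f$ along them. Since $v$ is only continuous, we put it into a Cauchy--Riemann equation instead of an ordinary differential equation. The argument has three steps.

\begin{enumerate}[\bfseries 1.,leftmargin=*]
\item Let the parameter be a smooth function $t(s)$ of a complex variable $s$, equal to $0$ for small $s$ and to $\tau$ for large $s$. If $u(s)\in\C^n$ solves
\begin{equation}\label{eq:CR-intro}
\dbar u=v(u,t)\,\dbar t,\qquad u(0)=0,
\end{equation}
then by \eqref{eq:v} the function $f(u(s),t(s))$ is holomorphic. Near $s=0$ it is the restriction of $f_0$ to a holomorphic arc through the origin, so its order is at least $\nu(f_0)$. Cauchy's formula expresses this fact by integrals over a large circle, where only $f_\tau$ appears.

\item We shrink the region where $t(s)$ varies to a point. In the limit we get a holomorphic arc $b+q(\sigma)$, with $q(0)=0$, along which $f_\tau$ has order at least $\nu(f_0)$. We do not know that the base point $b$ is the origin. However, \eqref{eq:CR-intro} is solved by a fixed point theorem, and this lets us prescribe $q$ in advance as \emph{any continuous function of $b$}.

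\item Put $m=\nu(f_\tau)$. We prescribe
\[
q=a\sigma+\kappa\,\overline{\nabla f_\tau(b)}\,\sigma^m,
\]
where the initial form of $f_\tau$ equals $1$ at $a\in\C^n$, and $\kappa\gg 0$. Along this arc $f_\tau$ has order at most $m$, wherever $b$ lies: the first term ensures this near the origin, and the second one elsewhere. Hence $\nu(f_0)\leq m$.
\end{enumerate}

\subsection{Outline}
Section \ref{sec:prelim} lists the textbook results which we use. In Section \ref{sec:LS} we construct $v$, including a proof of the L\^e--Saito--Teissier inequality. The three steps above, which are the new part of the article, are carried out in Section \ref{sec:arcs}. In Section \ref{sec:proof} we pass from holomorphic families to continuous families of formal series.

\subsection{Earlier work}
In 1971 Zariski asked whether the multiplicity of a reduced hypersurface germ is determined by its embedded topological type \cite{Zariski}. The Milnor number of an isolated singularity is determined by that type \cite{Le}, so Theorem \ref{theo:main} has the following consequence, also due to \cite{FP}.

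\begin{cor}
A continuous family of isolated hypersurface singularities of constant embedded topological type is equimultiple.
\end{cor}

For pairs of germs which are not required to lie in a family, counterexamples to Zariski's question have recently been announced \cite{OAI1,OAI2}.

Before \cite{FP}, Theorem \ref{theo:main} was known in special cases, for instance for plane curves and for deformations of quasihomogeneous germs (Greuel \cite{Greuel}, O'Shea \cite{OShea}). The proof in \cite{FP} starts from McLean's description of the multiplicity in terms of the Floer cohomology of the iterates of the monodromy \cite{McLean}. It constructs a symplectic version of A'Campo's model of the monodromy and extends McLean's spectral sequence to it. Auyeung \cite{Auyeung} later gave a second proof, which combines the original spectral sequence with maps on Floer cohomology induced by cobordisms. These are the only proofs of the general case that we know of. Both rest on Floer theory and on log resolutions.

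Several of our ingredients are borrowed. The inequality of Section \ref{sec:LS} is due to L\^e--Saito \cite{LS} and Teissier \cite{Teissier}, and the formula for $v$ is the usual one, cf.\ Kuo \cite{Kuo}. Restricting this inequality to holomorphic arcs is an established way to get partial results on equimultiplicity, see \cite{Greuel,PT}. Solving Cauchy--Riemann equations by the Cauchy transform and a fixed point theorem is classical, see \cite{Vekua,NW}. Letting the parameter depend on the point of the domain, as in \eqref{eq:CR-intro}, is modelled on Floer's continuation maps \cite{Floer}. The use of arcs in place of Floer cohomology is suggested by the work of Budur, Fern\'andez de Bobadilla, L\^e and Nguyen on contact loci \cite{BFLN}, and this possibility is raised in \cite[\S 1.3]{FP}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}
We write $\B_r\subseteq\C^n$ and $\D_r\subseteq\C$ for the closed ball and the closed disk of radius $r$ about the origin, and $\PP^1=\C\cup\{\infty\}$. For $x,y\in\C^n$ we put $x\cdot y=\sum_i x_iy_i$, so $x\cdot\bar x=|x|^2$. For a holomorphic function $f(z,t)=f_t(z)$ we put $\nabla f=(\frac{\partial f}{\partial z_1},\dots,\frac{\partial f}{\partial z_n})$ and $\partial_tf=\frac{\partial f}{\partial t}$. The order of vanishing at $0$ of a holomorphic function of one variable is denoted by $\ord$; it may be infinite. For a compact space $X$, we denote by $\cC(X,\C^n)$ the Banach space of continuous maps $X\to\C^n$ with the supremum norm.

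\subsection{Three classical theorems}\label{sec:classical}
Apart from basic analysis and algebra, we use only the following results.

\begin{enumerate}[(A),leftmargin=*,itemsep=.4em]
\item\label{item:Schauder} \emph{Schauder's fixed point theorem} \cite[Theorem 11.1]{GT}. A continuous map from a nonempty compact convex subset of a Banach space to itself has a fixed point.

\item\label{item:finite} \emph{The local structure of finite maps}, see e.g.\ \cite[Chapter 5, \S 2]{GH}. Let $\Phi\colon(\C^k,0)\to(\C^k,0)$ be holomorphic. The \emph{local degree} of $\Phi$ at $x$ is $\dim_\C\mathcal{O}_{\C^k,x}/(\Phi-\Phi(x))$. Assume that the local degree $d$ at $0$ is finite. Then for every small enough open polydisk $Y$ about $0$ there is an open neighborhood $X$ of $0$, shrinking to $0$ together with $Y$, such that $\Phi\colon X\to Y$ is proper and the local degrees at the points of each fiber add up to $d$. There is a holomorphic function $\Delta\not\equiv0$ on $Y$ such that $\Phi$ is an unramified $d$-sheeted covering over $\{\Delta\neq0\}$. For a holomorphic function $h$ on $X$, the elementary symmetric functions $e_1,\dots,e_d$ of the values of $h$ on these sheets extend holomorphically to $Y$, and $h^d+\sum_{j=1}^d(-1)^j(e_j\circ\Phi)\,h^{d-j}=0$.

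\item\label{item:curve} \emph{Curve selection.} If $p$ lies in the closure of a constructible set $Z\subseteq\C^N$, then there is a holomorphic germ $c\colon(\C,0)\to(\C^N,p)$ such that $c(t)\in Z$ for all small $t\neq0$.
\end{enumerate}

\subsection{The Cauchy transform}
We write $\dbar=\partial/\partial\bar s$, where $s$ is the coordinate on $\C$, and understand this derivative in the sense of distributions. Recall that $\frac{1}{\pi s}$ is a fundamental solution of $\dbar$, and that a continuous function annihilated by $\dbar$ is holomorphic.

\begin{lema}\label{lem:chain}
Let $\Omega\subseteq\C$ be open, and let $y\colon\Omega\to\C^k$ be a continuous map such that $\dbar y$ is continuous. If $f$ is holomorphic on an open set containing $y(\Omega)$, then $\dbar(f\circ y)=\sum_i\frac{\partial f}{\partial y_i}(y)\,\dbar y_i$.
\end{lema}
\begin{proof}
For smooth $y$ this is the chain rule. In general, the mollifications $y^\varepsilon$ of $y$ satisfy $y^\varepsilon\to y$ and $\dbar y^\varepsilon\to\dbar y$ locally uniformly, so the formula passes to the limit.
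\end{proof}

Fix, once and for all, a smooth function $\chi\colon\C\to[0,1]$ such that $\chi(s)=0$ for $|s|\leq\frac12$ and $\chi(s)=1$ for $|s|\geq1$. For $h\in\cC(\D_1,\C^n)$, the product $h\,\dbar\chi$ extends by zero to a continuous map on $\C$.

\begin{lema}\label{lem:T}
There is a compact linear operator $T\colon\cC(\D_1,\C^n)\to\cC(\PP^1,\C^n)$ such that for every $h$ we have $(Th)(0)=0$ and $\dbar(Th)=h\,\dbar\chi$ on $\C$.
\end{lema}
\begin{proof}
Put $k_s(\zeta)=\frac{1}{\pi(s-\zeta)}$ for $s\in\C$, and $k_\infty=0$. The map $s\mapsto k_s$ from $\PP^1$ to $L^1(\D_1)$ is continuous. At finite points this follows from the continuity of translations in $L^1_{\mathrm{loc}}$, and at $\infty$ from the uniform convergence $k_s\to0$. Define
\[
(Th)(s)=\int_{\D_1}\bigl(k_s(\zeta)-k_0(\zeta)\bigr)\,h(\zeta)\,\dbar\chi(\zeta)\,dA(\zeta),
\]
where $dA$ is the area measure. Up to an additive constant, this is the convolution of $h\,\dbar\chi$ with the fundamental solution, so both identities hold. Moreover,
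\[
|(Th)(s)-(Th)(s')|\leq\|h\|\cdot\sup|\dbar\chi|\cdot\|k_s-k_{s'}\|_{L^1(\D_1)}\qquad\text{for } s,s'\in\PP^1.
\]
Thus $T$ maps the unit ball to a bounded equicontinuous family, and is compact by the Arzel\`a--Ascoli theorem.
\end{proof}

\section{A continuous vector field tangent to the level sets}\label{sec:LS}

The hypothesis on the Milnor number enters through the following known result \cite{LS,Teissier}. We prove it here to keep the article self-contained.

\begin{prop}\label{prop:LS}
Let $f$ be holomorphic near $0\in\C^n\times\C$. Assume that $f_t(0)=0$ and $\mu(f_t)=\mu$ for all small $t$, where $1\leq\mu<\infty$. Then on some neighborhood of the origin the following hold.
\begin{enumerate}[(a)]
\item\label{item:crit} We have $\nabla f(z,t)=0$ if and only if $z=0$.
\item\label{item:ineq} We have $|\partial_tf|\leq C|\nabla f|^{1+1/\mu}$ for some constant $C$.
\item\label{item:field} There is a continuous map $v$ with values in $\C^n$ such that $\partial_tf+\nabla f\cdot v=0$.
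\end{enumerate}
\end{prop}

\begin{proof}
\ref{item:crit} The map $\Phi(z,t)=(\nabla f(z,t),t)$ has local degree $\mu(f_t)=\mu$ at each point $(0,t)$. Choose $\Phi\colon X\to Y$ and $\Delta$ as in \ref{item:finite}, and denote the coordinates on $Y$ by $(\xi,t)$. Shrinking $Y$, and replacing $X$ by its preimage, we can assume that $(0,t)\in X$ whenever $(0,t)\in Y$. This point accounts for the whole degree $\mu$, so $\Phi^{-1}(0,t)=\{(0,t)\}$.

\smallskip
\ref{item:ineq} Let $e_1,\dots,e_\mu$ be the functions on $Y$ associated in \ref{item:finite} to $h=\partial_tf$. We claim that the Taylor series of $e_k$ has no terms of degree at most $k$ in $\xi$.

Write $\Delta=\sum_{j\geq l}\Delta_j$, where $\Delta_j(\xi,t)$ is homogeneous of degree $j$ in $\xi$ and $\Delta_l\not\equiv0$. Fix $(\xi_0,t_0)\in Y$ such that $\Delta_l(\xi_0,t_0)\neq0$. The function $\lambda^{-l}\Delta(\lambda\xi_0,t)$ is holomorphic and nonzero near $(\lambda,t)=(0,t_0)$. So there are $\lambda_0>0$ and a small open disk $U$ about $t_0$ such that $\Delta(\lambda\xi_0,t)\neq0$ for all $(\lambda,t)\in(0,\lambda_0)\times U$. This set is simply connected. Hence the fiber $\Phi^{-1}(\lambda\xi_0,t)$ consists of points $(x_j(\lambda,t),t)$, $j=1,\dots,\mu$, where each map $x_j$ is smooth, and is holomorphic in $t$. By \ref{item:crit} and the properness of $\Phi$, we have $x_j(\lambda,t)\to0$ as $\lambda\to0$, uniformly in $t\in U$. Put
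\[
L_j(\lambda,t)=f(x_j(\lambda,t),t)-\lambda\,\xi_0\cdot x_j(\lambda,t).
\]
Since $\nabla f(x_j,t)=\lambda\xi_0$, the derivatives of $x_j$ cancel when we differentiate $L_j$, and we get
\[
\frac{\partial L_j}{\partial\lambda}=-\xi_0\cdot x_j,\qquad \frac{\partial L_j}{\partial t}=(\partial_tf)(x_j,t).
\]
As $\lambda\to0$ we have $L_j\to f(0,t)=0$. Integrating the first equality therefore gives $\sup_{t\in U}|L_j(\lambda,t)|=o(\lambda)$. By Cauchy's estimate on $U$, the second one gives $(\partial_tf)(x_j(\lambda,t_0),t_0)=o(\lambda)$. It follows that $e_k(\lambda\xi_0,t_0)=o(\lambda^k)$. Thus the homogeneous parts of $e_k$ of degree at most $k$ in $\xi$ vanish at $(\xi_0,t_0)$. Such points are dense in $Y$, so the claim follows.

By the claim, there is $C_0\geq1$ such that near the origin
\[
|e_k(\xi,t)|\leq C_0|\xi|^{k+1}\leq\bigl(C_0|\xi|^{1+1/\mu}\bigr)^k\qquad\text{for }k=1,\dots,\mu.
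\]
Every root of a polynomial $y^\mu+\sum_k c_ky^{\mu-k}$ has modulus at most $2\max_k|c_k|^{1/k}$. Applying this to the equation for $h=\partial_tf$ in \ref{item:finite}, we get \ref{item:ineq} with $C=2C_0$.

\smallskip
\ref{item:field} Put $v=-\partial_tf\,\overline{\nabla f}/|\nabla f|^2$ for $z\neq0$, and $v=0$ for $z=0$. By \ref{item:ineq} we have $|v|\leq C|\nabla f|^{1/\mu}$, so $v$ is continuous. The required equality is clear for $z\neq0$, and extends by continuity.
\end{proof}

\section{Arcs with a moving base point}\label{sec:arcs}

By a \emph{field of arcs} on $\B_r$ we mean a continuous map $q\colon\B_r\times\C\to\C^n$ which is holomorphic in the second variable and satisfies $q(b,0)=0$ for all $b$. It attaches to each point $b\in\B_r$ the arc $\sigma\mapsto b+q(b,\sigma)$. The next two propositions bound the order of a function along these arcs in opposite directions.

\begin{prop}\label{prop:lower}
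Let $f$ be holomorphic on a neighborhood of $\B_{2r}\times\D_\delta$, and let $v\colon\B_{2r}\times\D_\delta\to\C^n$ be a continuous map such that $\partial_tf+\nabla f\cdot v=0$. Let $\tau\in\D_\delta$ satisfy
\begin{equation}\label{eq:small}
|\tau|\cdot\|T\|\cdot\sup|v|\leq r,
\end{equation}
where $T$ is the operator from Lemma \ref{lem:T}. Then for every field of arcs $q$ on $\B_r$ there is a point $b\in\B_r$ such that
\[
\ord f_\tau(b+q(b,\sigma))\geq\nu(f_0).
\]
\end{prop}

\begin{prop}\label{prop:upper}
Let $g$ be holomorphic on a neighborhood of $\B_r$. Assume that $g(0)=0$ and that $g$ has no critical points in $\B_r\setminus\{0\}$. Then there is a field of arcs $q$ on $\B_r$ such that for every point $b\in\B_r$ we have
\[
\ord g(b+q(b,\sigma))\leq\nu(g).
\]
\end{prop}

Note that condition \eqref{eq:small} does not involve $q$. We may therefore fix $\tau$ first, and then take for $q$ the field provided by Proposition \ref{prop:upper} for $g=f_\tau$.

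\begin{proof}[Proof of Proposition \ref{prop:lower}]
Since $q$ is continuous and vanishes on the compact set $\B_r\times\{0\}$, there is $\rho>0$ such that $|q|\leq r$ on $\B_r\times\D_{2\rho}$. Let $\cK\subseteq\cC(\PP^1,\C^n)$ be the closure of the set
\[
\{\,\tau\, Th \ :\ h\in\cC(\D_1,\C^n),\ \|h\|\leq\sup|v|\,\}.
\]
By Lemma \ref{lem:T}, the set $\cK$ is compact, convex and nonempty. Every $w\in\cK$ satisfies $w(0)=0$ and, by \eqref{eq:small}, $\|w\|\leq r$.

\smallskip
\noindent\textbf{Step 1: solving the equation.} Fix $\eta\in(0,\rho]$. For $w\in\cK$ put
\[
u_w(s)=w(s)+q(w(\infty),\eta s),\qquad |s|\leq2\rho/\eta.
\]
This map takes values in $\B_{2r}$, and its domain contains $\D_1$. Hence we can define
\[
\Psi\colon\cK\to\cK,\qquad\Psi(w)=\tau\,T\bigl(v(u_w,\tau\chi)|_{\D_1}\bigr).
\]
The map $\Psi$ is continuous, because $q$ and $v$ are uniformly continuous on $\B_r\times\D_{2\rho}$ and $\B_{2r}\times\D_\delta$, respectively. By Schauder's theorem \ref{item:Schauder}, it has a fixed point $w_\eta\in\cK$. Put $u=u_{w_\eta}$. Since $u-w_\eta$ is holomorphic and vanishes at $0$, Lemma \ref{lem:T} gives
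\begin{equation}\label{eq:CR}
\dbar u=v(u,\tau\chi)\,\tau\,\dbar\chi\quad\text{on }\{|s|<2\rho/\eta\},\qquad u(0)=0.
\end{equation}

\smallskip
\noindent\textbf{Step 2: a holomorphic function.} Put $F(s)=f(u(s),\tau\chi(s))$. By Lemma \ref{lem:chain} and \eqref{eq:CR},
\[
\dbar F=(\nabla f\cdot v+\partial_tf)(u,\tau\chi)\ \tau\,\dbar\chi=0,
\]
so $F$ is holomorphic on $\{|s|<2\rho/\eta\}$. For $|s|<\frac12$ we have $\chi=0$, so there $u$ is holomorphic and $F=f_0\circ u$. Since $u(0)=0$, it follows that $\ord F\geq\nu(f_0)$.

Apply Cauchy's formula to the function $\sigma\mapsto F(\sigma/\eta)$ on the circle $|\sigma|=\rho$. On this circle $|\sigma/\eta|\geq1$, so $\chi(\sigma/\eta)=1$. We obtain
\begin{equation}\label{eq:Cauchy}
\oint_{|\sigma|=\rho}f_\tau\bigl(w_\eta(\sigma/\eta)+q(w_\eta(\infty),\sigma)\bigr)\,\frac{d\sigma}{\sigma^{k+1}}=0\qquad\text{for }0\leq k<\nu(f_0).
\end{equation}

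\smallskip
\noindent\textbf{Step 3: passing to the limit.} The compact set $\cK$ does not depend on $\eta$. Hence there is a sequence $\eta_j\to0$ such that $w_{\eta_j}$ converges uniformly on $\PP^1$ to some $w\in\cK$. Put $b=w(\infty)\in\B_r$. Then $w_{\eta_j}(\infty)\to b$. Since $w$ is continuous at $\infty$, we also have
\[
|w_{\eta_j}(\sigma/\eta_j)-b|\leq\|w_{\eta_j}-w\|+|w(\sigma/\eta_j)-w(\infty)|\to0
\]
uniformly on the circle $|\sigma|=\rho$. Thus \eqref{eq:Cauchy} becomes, in the limit,
\[
\oint_{|\sigma|=\rho}f_\tau(b+q(b,\sigma))\,\frac{d\sigma}{\sigma^{k+1}}=0\qquad\text{for }0\leq k<\nu(f_0).
\]
The function $f_\tau(b+q(b,\sigma))$ is holomorphic for $|\sigma|<2\rho$, so its order is at least $\nu(f_0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Put $m=\nu(g)$, so $1\leq m<\infty$. Choose $a\in\C^n$ at which the homogeneous part of $g$ of degree $m$ takes the value $1$. Let $c(b)$ be the coefficient of $\sigma^m$ in the Taylor series of $g(b+a\sigma)$. The function $c$ is continuous on $\B_r$, and $c(0)=1$. The compact set $\{b\in\B_r:\Re c(b)\leq0\}$ does not contain the origin, so $|\nabla g|$ has a positive lower bound on it. Hence for $\kappa>0$ large enough we have
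\begin{equation}\label{eq:positive}
\Re c(b)+\kappa|\nabla g(b)|^2>0\qquad\text{for all }b\in\B_r.
\end{equation}
Put $q(b,\sigma)=a\sigma+\kappa\,\overline{\nabla g(b)}\,\sigma^m$. This is a field of arcs. For each $b$, Taylor's formula gives
\begin{align*}
g(b+q(b,\sigma))&=g(b+a\sigma)+\kappa\,\nabla g(b+a\sigma)\cdot\overline{\nabla g(b)}\,\sigma^m+O(\sigma^{2m})\\
&=g(b+a\sigma)+\kappa|\nabla g(b)|^2\sigma^m+O(\sigma^{m+1}).
\end{align*}
The coefficient of $\sigma^m$ is $c(b)+\kappa|\nabla g(b)|^2$, which is nonzero by \eqref{eq:positive}.
\end{proof}

\section{Proof of Theorem \ref{theo:main}}\label{sec:proof}

We first reduce to holomorphic families. This step is standard, cf.\ \cite[Lemma 8.1]{FP}.

\begin{lema}\label{lem:reduction}
Suppose that Theorem \ref{theo:main} fails for some family with Milnor number $\mu$. Then $\mu\geq1$, and there is a function $f$, holomorphic near $0\in\C^n\times\C$, such that $f_t(0)=0$ and $\mu(f_t)=\mu$ for all small $t$, and $\nu(f_t)<\nu(f_0)$ for all small $t\neq0$.
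\end{lema}
\begin{proof}
A series in $\fm$ with Milnor number $0$ has multiplicity $1$, so $\mu\geq1$. For any ideal $I\subseteq R$, Nakayama's lemma shows that the chain of ideals $I+\fm^j$, $j\geq0$, decreases strictly until it reaches $I$. Hence
\begin{equation}\label{eq:Nakayama}
\min\{k,\dim_\C R/I\}\leq\dim_\C R/(I+\fm^k)\leq\dim_\C R/I\qquad\text{for all }k\geq0.
\end{equation}

Let $g\in\fm$ have Milnor number $\mu$, and let $p$ be the sum of its terms of degree at most $\mu+1$. By \eqref{eq:Nakayama} we have $\fm^\mu\subseteq J(g)$. Since $J(g)\subseteq\fm^{\nu(g)-1}$, we get $\nu(g)\leq\mu+1$, so $\nu(p)=\nu(g)$. The partial derivatives of $g-p$ lie in $\fm^{\mu+1}\subseteq\fm J(g)$, so $J(p)=J(g)$ by Nakayama's lemma, and $\mu(p)=\mu$.

Let $P$ be the space of polynomials of degree at most $\mu+1$ without constant term, and let $M=\{p\in P:\mu(p)=\mu\}$. Truncating the given family as above, we obtain a continuous path in $M$ along which $\nu$ is not constant. So there is a point $p_0\in M$ at which $\nu|_M$ is not locally constant. Since $\nu\leq\nu(p_0)$ near $p_0$, this point lies in the closure of
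\[
Z=\{p\in M:\nu(p)<\nu(p_0)\}.
\]
By \eqref{eq:Nakayama}, the inequality $\mu(p)\geq k$ is equivalent to $\dim_\C R/(J(p)+\fm^k)\geq k$. The latter is an upper bound on the rank of a matrix whose entries are linear in $p$, so it defines a Zariski closed subset of $P$. Therefore $M$ and $Z$ are constructible. Curve selection \ref{item:curve} gives a holomorphic germ $t\mapsto f_t\in P$ with $f_0=p_0$ and $f_t\in Z$ for small $t\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Suppose that the theorem fails, and let $f$ be as in Lemma \ref{lem:reduction}. Choose $r,\delta>0$ such that the conclusions of Proposition \ref{prop:LS} hold on a neighborhood of $\B_{2r}\times\D_\delta$, and let $v$ be the map from part \ref{item:field}. Fix $\tau\in\D_\delta\setminus\{0\}$ so small that \eqref{eq:small} holds and $\nu(f_\tau)<\nu(f_0)$.

By Proposition \ref{prop:LS}\ref{item:crit}, the function $f_\tau$ has no critical points in $\B_r\setminus\{0\}$. Let $q$ be the field of arcs given by Proposition \ref{prop:upper} for $g=f_\tau$, and let $b\in\B_r$ be the point given by Proposition \ref{prop:lower} for this $q$. Then
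\[
\nu(f_0)\leq\ord f_\tau(b+q(b,\sigma))\leq\nu(f_\tau),
\]
a contradiction.
\end{proof}

\begin{remark}
The base point in Proposition \ref{prop:lower} can really move. For $f=(z+t)^2$ and $v=-1$, the only possible choice is $b=-\tau$. The example $f=z^3+tz^2$, in which the multiplicity drops, shows why Proposition \ref{prop:LS} is needed: here equation \eqref{eq:v} forces $v=-z/(3z+2t)$, which is unbounded near the origin.
\end{remark}

\begin{remark}
The symplectic method of \cite{FP} yields more than Theorem \ref{theo:main}. For instance, it shows that the mod $2$ Borel--Moore homology of the Milnor fiber of the initial form is constant in a $\mu$-constant family \cite[Remark 8.2]{FP}. We do not reprove these further results.
\end{remark}

\begin{thebibliography}{BFLN22}

\bibitem[Auy23]{Auyeung}
S.~Auyeung, \emph{Adjacent singularities, TQFTs, and Zariski's multiplicity conjecture}, arXiv:2308.13925.

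\bibitem[BFLN22]{BFLN}
N.~Budur, J.~Fern\'andez de Bobadilla, Q.~T.~L\^e and H.~D.~Nguyen, \emph{Cohomology of contact loci}, J. Differential Geom. \textbf{120} (2022), 389--409.

\bibitem[FP24]{FP}
J.~Fern\'andez de Bobadilla and T.~Pe{\l}ka, \emph{Symplectic monodromy at radius zero and equimultiplicity of $\mu$-constant families}, Ann. of Math. (2) \textbf{200} (2024), 153--299; arXiv:2204.07007.

\bibitem[Flo89]{Floer}
A.~Floer, \emph{Symplectic fixed points and holomorphic spheres}, Comm. Math. Phys. \textbf{120} (1989), 575--611.

\bibitem[GT83]{GT}
D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem[Gre86]{Greuel}
G.-M.~Greuel, \emph{Constant Milnor number implies constant multiplicity for quasihomogeneous singularities}, Manuscripta Math. \textbf{56} (1986), 159--166.

\bibitem[GH78]{GH}
P.~Griffiths and J.~Harris, \emph{Principles of algebraic geometry}, Wiley, 1978.

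\bibitem[Kuo69]{Kuo}
T.-C.~Kuo, \emph{On $C^0$-sufficiency of jets of potential functions}, Topology \textbf{8} (1969), 167--171.

\bibitem[L\^e73]{Le}
L\^e D\~ung Tr\'ang, \emph{Topologie des singularit\'es des hypersurfaces complexes}, Ast\'erisque \textbf{7--8} (1973), 171--182.

\bibitem[LS73]{LS}
L\^e D\~ung Tr\'ang and K.~Saito, \emph{La constance du nombre de Milnor donne des bonnes stratifications}, C. R. Acad. Sci. Paris S\'er. A \textbf{277} (1973), 793--795.

\bibitem[McL19]{McLean}
M.~McLean, \emph{Floer cohomology, multiplicity and the log canonical threshold}, Geom. Topol. \textbf{23} (2019), 957--1056.

\bibitem[NW63]{NW}
A.~Nijenhuis and W.~B.~Woolf, \emph{Some integration problems in almost-complex and complex manifolds}, Ann. of Math. (2) \textbf{77} (1963), 424--489.

\bibitem[OAI26a]{OAI1}
OpenAI, \emph{Ambiently homeomorphic isolated hypersurfaces of multiplicities two and three}, preprint, September 2026, \url{https://github.com/openai/math}.

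\bibitem[OAI26b]{OAI2}
OpenAI, \emph{Ambiently homeomorphic isolated hypersurface germs in $\C^4$ with multiplicities four and five}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[O'S87]{OShea}
D.~B.~O'Shea, \emph{Topologically trivial deformations of isolated quasihomogeneous hypersurface singularities are equimultiple}, Proc. Amer. Math. Soc. \textbf{101} (1987), 260--262.

\bibitem[PT12]{PT}
C.~Pl\'enat and D.~Trotman, \emph{On the multiplicities of families of complex hypersurface-germs}, arXiv:1202.5177.

\bibitem[Tei73]{Teissier}
B.~Teissier, \emph{Cycles \'evanescents, sections planes et conditions de Whitney}, Ast\'erisque \textbf{7--8} (1973), 285--362.

\bibitem[Vek62]{Vekua}
I.~N.~Vekua, \emph{Generalized analytic functions}, Pergamon Press, 1962.

\bibitem[Zar71]{Zariski}
O.~Zariski, \emph{Some open questions in the theory of singularities}, Bull. Amer. Math. Soc. \textbf{77} (1971), 481--491.

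\end{thebibliography}

\end{document}
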